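\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{K-stability of intersections of quadrics via resultants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth complete intersection of $c\geq 2$ quadrics of dimension at least $2c-1$ is K-stable, as is every smooth Fano complete intersection of three quadrics. The main tool is an upper bound for the expected vanishing order of a valuation in terms of the resultant of the second fundamental form. For arbitrary codimension, the bound shows that a destabilising valuation must be centred at points lying on too many lines.
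\end{abstract}

\maketitle

\section{Introduction}

A complex Fano manifold with finite automorphism group carries a K\"ahler-Einstein metric exactly when it is K-stable \cite{CDS, tian}. The criterion of Fujita and Li expresses K-stability as a single inequality, which has to be checked for every divisorial valuation \cite{fujita, li}. Doing so remains difficult even for the most classical Fano manifolds. It is conjectured that all smooth Fano complete intersections in projective space, apart from linear spaces and quadrics, are K-stable \cite[Conjectures 1.1 and 1.2]{CDG}; see also \cite[Problem 6]{XZ}.

Most of what is known concerns hypersurfaces, for which we refer to \cite{AZ, LX}. In higher codimension, Campo, DeVleming and Duarte Guerreiro have shown that the general member of each family is K-stable \cite{CDG}. Results covering all smooth members are much scarcer. Arezzo, Ghigi and Pirola treat intersections of two quadrics, using the symmetries that come from simultaneous diagonalisation \cite{AGP}. In index one, Zhuang treats varieties whose dimension is at least ten times their codimension \cite{zhuang}, and Hu treats hypersurfaces in quadrics \cite{hu}. For three quadrics, Abban and Zhuang settle the case of threefolds \cite{AZ}.

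Our main result proves the conjecture for intersections of quadrics whose index is at least their codimension.

\begin{theorem}\label{thm:main}
Let $X\subset\pr^{n+c}$ be a smooth complete intersection of $c\geq 2$ quadrics. If $n\geq 2c-1$, then $X$ is K-stable. In particular, over the complex numbers $X$ admits a K\"ahler-Einstein metric.
\end{theorem}

For three quadrics, the same method also handles the remaining dimensions.

\begin{theorem}\label{thm:three}
Every smooth Fano complete intersection of three quadrics is K-stable.
\end{theorem}

Write $L=\scO_X(1)$ and $r=n+1-c$, so that $-K_X=rL$. For a prime divisor $F$ over $X$, let $A_X(F)$ be its log discrepancy and $S(F)$ the expected vanishing order of $L$ along $F$. We must show that $A_X(F)>rS(F)$. The lines through a general point of $X$ form a family of dimension $r-2$, and we call a point \emph{regular} if the lines through it form a family of this dimension. When $r=1$, this means that no line passes through the point.

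\begin{theorem}\label{thm:regular}
Let $X$ be any smooth Fano complete intersection of quadrics. If the centre of $F$ contains a regular point, then
$$A_X(F)\geq\frac{n+1}{2}S(F).$$
\end{theorem}

Since $r<(n+1)/2$ when $n\leq 2c-2$, in that range only divisors centred in the non-regular locus can violate K-stability. We are not able to exclude such divisors in general. Thus for $c\geq 4$ and $n\leq 2c-2$ our results fall short of the full conjecture, and we do not treat equations of higher degree.

The proof begins by attaching to $F$ a lattice $M$ in the tangent space at the generic point of $X$. The second fundamental form consists of $c$ quadratic forms on this space, and we write $\mu(M)$ for the normalised order of vanishing of their resultant on $M$. The central estimate is
\begin{equation}\label{eqn:intro}
(n+1)S(F)\leq A_X(F)+\mu(M).
\end{equation}
It is obtained from a Wronskian, by comparing the sections of $kL$ with the polynomials of degree at most $2k$ in $n$ variables. The invariant $\mu(M)$ is in turn controlled by Chow weights of the variety of lines through a point of the centre. This reduces a question about arbitrary valuations to one about diagonal weights.

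Several ingredients have precedents. The use of tangent hyperplanes and of the regularity condition comes from Pukhlikov's method of hypertangent divisors \cite{pukhlikov}. Linearising at a well-chosen point, and then applying invariant theory to the second fundamental form, parallels Gressman's work on affine curvature \cite{gressman}. The relation between resultants and the growth of determinants appears in the work of DeMarco and Rumely \cite{DR}. Stability of smooth complete intersections in geometric invariant theory was studied by Benoist \cite{benoist}, and our use of Nadel vanishing is close to that in \cite{zhuang}.

\subsection*{Outline}
Section \ref{sec:prelims} collects what we need on valuations, lines and resultants. Section \ref{sec:wronskian} proves \eqref{eqn:intro} and Theorem \ref{thm:regular}. Section \ref{sec:chow} bounds the Chow weights of smooth intersections of quadrics. Theorems \ref{thm:main} and \ref{thm:three} are proved in Section \ref{sec:proofs}.

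\subsection*{Notation}
The ground field $\Bbbk$ is algebraically closed of characteristic zero. We need this generality, as some statements will be applied over algebraic closures of residue fields. Valuations are written additively and are trivial on $\Bbbk$; we often call the valuation of an element its \emph{order}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Valuations and K-stability}

For a prime divisor $F$ over $X$, set
$$S(F)=\frac{1}{L^n}\int_0^\infty\Vol(L-tF)\,dt.$$
If $\{s_i\}$ is a basis of $H^0(X,kL)$ compatible with the filtration by order of vanishing along $F$, then by \cite{BJ}
\begin{equation}\label{eqn:S}
\sum_i\ord_F(s_i)=S(F)\,L^n\,\frac{k^{n+1}}{n!}+o(k^{n+1}).
\end{equation}

\begin{theorem}[\cite{fujita, li}]\label{thm:FL}
Let $X$ be a Fano manifold with $-K_X=rL$. If $A_X(F)>rS(F)$ for every prime divisor $F$ over $X$, then $X$ is K-stable.
\end{theorem}

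We call a derivation $D$ of a valued field $(K,w)$ \emph{bounded} if $w(Dg)\geq w(g)$ for all $g\in K$.

\begin{lemma}\label{lem:derivations}
Suppose $w$ is discrete, and extend it to an algebraic extension of $K$. Then the unique extension of a bounded derivation is bounded.
\end{lemma}

\begin{proof}
Boundedness means that $D$ preserves the valuation ring and that $D\pi/\pi$ is integral for a uniformiser $\pi$. We may assume that the extension is finite, and pass to completions. In residue characteristic zero, the extension consists of an unramified extension followed by the extraction of a root of a uniformiser. Both conditions survive each of these steps.
\end{proof}

\subsection{Lines}

Let $X\subset\pr(V)$ be a smooth complete intersection of $c$ quadrics, with affine cone $\hat X$. We regard its equations as symmetric bilinear forms $Q_\lambda$, or as maps $Q_\lambda\colon V\to V^*$, depending linearly on $\lambda\in\Lambda=\Bbbk^c$. Smoothness says that $Q_\lambda x\neq 0$ whenever $\lambda\neq 0$ and $x\in\hat X\setminus\{0\}$. The following is the usual finiteness of the Gauss map.

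\begin{lemma}\label{lem:gauss}
For a subspace $W\subset V^*$, the set of pairs $([x],[\lambda])\in X\times\pr(\Lambda)$ with $Q_\lambda x\in W$ has dimension at most $\dim W-1$.
\end{lemma}

\begin{proof}
The morphism $([x],[\lambda])\mapsto[Q_\lambda x]$ pulls $\scO(1)$ back to an ample line bundle, so it is finite.
\end{proof}

For $x\in\hat X\setminus\{0\}$, let
$$T_x=\{u\in V: Q_\lambda(x,u)=0\text{ for all }\lambda\}/\Bbbk x.$$
The $Q_\lambda$ induce forms $q_\lambda$ on $T_x$. Their zero scheme $C_x\subset\pr(T_x)$ parametrises the lines through $x$, and $x$ is regular precisely when $q_1,\dots,q_c$ is a regular sequence. If $X$ is Fano and $x$ is general, then all lines through $x$ are free, so $C_x$ is smooth of dimension $r-2$ \cite[II.3]{kollar}. For $u\in C_x$, put
$$d(u)=\dim\{\lambda: q_\lambda(u,\cdot)=0\}.$$

\begin{lemma}\label{lem:lines}
Let $x$ be any point of $X$.
\begin{enumerate}[(i)]
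\item If $d(u)\geq d\geq 1$ on a subvariety $\Sigma\subset C_x$, then $\dim\Sigma+d\leq c-1$.
\item Outside a subset of dimension at most $c-2$, the scheme $C_x$ is smooth of codimension $c$.
\item If $C_x$ has a component of codimension $c-e$ with $e\geq 1$, then $2e\leq c-r+1$. In particular, every point is regular when $r\geq c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W=\{Q_\lambda x:\lambda\in\Lambda\}$. If $q_\lambda(u,\cdot)=0$, then $Q_\lambda y\in W$ for every $y$ on the line spanned by $x$ and $u$. These pairs $([y],[\lambda])$ form a family of dimension at least $(\dim\Sigma+1)+(d-1)$. So $(i)$ follows from Lemma \ref{lem:gauss}, and $(ii)$ is the case $d=1$. A component as in $(iii)$ has dimension $r-2+e$ and satisfies $d(u)\geq e$, so $(iii)$ also follows from $(i)$.
\end{proof}

\subsection{Resultants over valued fields}

We refer to \cite[Chapter 13]{GKZ} for resultants. Let $(K,w)$ be a discretely valued field containing $\Bbbk$, with valuation ring $O$ and uniformiser $\pi$. Let $q=(q_1,\dots,q_c)$ be a regular sequence of quadratic forms on a $K$-vector space $T$ of dimension $m$. Given $\xi_1,\dots,\xi_c\in T$, write $\Res(q;\xi_1,\dots,\xi_c)$ for the resultant of the $c$ forms $q_j(\sum t_i\xi_i)$. This is a non-zero form of degree $2^c$ in the Pl\"ucker coordinates of $\xi_1\wedge\dots\wedge\xi_c$, namely the Chow form of $\{q=0\}$.

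\begin{definition}
For a lattice $M\subset T$, set
$$\mu(M)=2^{-c}\min_{\xi_i\in M}w\big(\Res(q;\xi_1,\dots,\xi_c)\big).$$
If $q$ is defined over $\Bbbk$ in coordinates $y_1,\dots,y_m$, and $b_1\geq\dots\geq b_m$ are integers, we write $\mu(q,b)$ for the invariant of the lattice $\{w(y_i)\geq b_i\}$ over $\Bbbk(\pi)$.
\end{definition}

The minimum is the least order of a coefficient of the Chow form in a basis of $M$. It is therefore unchanged by extension of the valued field. We record three elementary properties. Let $M_0$ be a lattice on which $q$ is integral, with coordinates $y_i$. Let $M=\{w(y_i)\geq a_i\}$, where $a_1\geq\dots\geq a_m\geq 0$.

First, if the resultant is computed in the coordinates $y_i$, its transformation law gives
\begin{equation}\label{eqn:dual}
\min_{\ell_i\in M^*}w\big(\Res(q,\ell_1,\dots,\ell_{m-c})\big)=2^c\Big(\mu(M)-\sum a_i\Big).
\end{equation}

Second, comparing monomials of the Chow form gives
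\begin{equation}\label{eqn:compare}
\mu(M)\leq\mu(M_0)+a_1+\dots+a_c.
\end{equation}
If the reduction $\bar q$ is a regular sequence, then also $\mu(M_0)=0$ and $\mu(M)\leq\mu(\bar q,a)$.

Third, suppose $q$ is defined over $\Bbbk$. Let $T'$ be a subspace on which $y_1=\dots=y_l=0$ and on which the last $l'$ coordinates are general linear combinations of the remaining ones. If $q|_{T'}$ is a regular sequence, an inclusion of lattices gives
\begin{equation}\label{eqn:window}
\mu(q,b)\leq\mu\big(q|_{T'},(b_{l+1},\dots,b_{m-l'})\big).
\end{equation}

The \emph{order} of a finite linearly independent family of polynomials, or of power series with bounded coefficients, is the infimum of the orders of the maximal minors of its coefficient matrix. Resultants govern the growth of such orders; compare \cite{DR}.

\begin{lemma}\label{lem:cayley}
Let $R=\Bbbk[x_1,\dots,x_{m+s}]/(f_1,\dots,f_s)$ be a graded complete intersection, with $s\geq 0$. Let $g_1,\dots,g_m$ be forms over a valued field $K$ with $\Res(f,g)\neq 0$, and let $\{h_a\}$ be a homogeneous basis of the free $K[g]$-module $R\otimes K$. Denote by $I(\nu)$ the order of the determinant of the products $g^\alpha h_a$ of degree $\nu$, relative to a $\Bbbk$-basis of $R_\nu$. Then
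$$I(\nu)=\frac{w(\Res(f,g))}{\prod\deg g_i}\cdot\frac{\nu^m}{m!}+O(\nu^{m-1}).$$
\end{lemma}

\begin{proof}
Put $I(t)=\sum I(\nu)t^\nu$. It suffices to show that the coefficients of $I(t)\prod(1-t^{\deg g_i})$ are eventually equal to $w(\Res(f,g))$.

Suppose $s=0$. The Koszul complex of $g$ is exact in large degree. By Cayley's formula, its determinant in the monomial bases is the resultant \cite[Chapter 13]{GKZ}. In the bases $g^\alpha h_a$ the complex is defined over $\mathbb{Q}$, so its determinant has order zero. Comparing the two choices of bases proves the claim.

In general, apply this to the sequence $(f,g)$ in the polynomial ring. Filtering by powers of the ideal $(f)$ shows that the corresponding series is $I(t)/\prod(1-t^{\deg f_j})$, and the claim follows.
\end{proof}

\subsection{Generic roots}\label{sec:roots}

Let $M$ and $q$ be as above, with $m>c$. After a general $\Bbbk$-linear change, write the coordinates on $M$ as $(z_0,z',z'')$, where $z''$ consists of $c$ coordinates. Take a scalar $\theta_0$, a vector $\theta'$ and a matrix $\theta''$ of indeterminates. Let $\Omega$ be an algebraic closure of $K(\theta)$, with an extension of the Gauss valuation. We keep the same notation for lattices after extending scalars to $\Omega$.

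Consider the generic subspace of dimension $c+1$,
$$\Pi=\{z'=\theta'z_0+\theta''z''\}.$$
On $\Pi$, the resultant $\Res(q,\ell)$ is a constant times the product of the values of $\ell$ at the $2^c$ zeros of $q$. By generality of the coordinates, $\Res(q,z_0)$ has the least possible order, namely $2^c\mu(M)$. Hence $z_0$ is a unit at every zero which is primitive in $M$. We normalise the zeros by $z_0=\theta_0$ and call them the \emph{generic roots}. Each generic root $\xi$ has the following properties.

\begin{enumerate}[(a)]
\item It is primitive in $M$. Its reduction is a generic point of a subvariety of $\pr(M/\pi M)$ of dimension at least $m-1-c$, since this subvariety meets a generic subspace $\pr^c$.
\item The $m-c$ derivations $\partial/\partial\theta_0$ and $\partial/\partial\theta'_i$ are bounded, by Lemma \ref{lem:derivations}. The corresponding derivatives of $\xi$, together with a basis of $M\cap\Pi\cap\{z_0=0\}$, form a basis of $M$. This is seen by differentiating $z_0(\xi)=\theta_0$ and $(z'-\theta''z'')(\xi)=\theta_0\theta'$.
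\end{enumerate}

Let $J(\xi)$ be the least order of a $c\times c$ minor of $dq_\xi$ on $M$. The derivatives in (b) lie in the kernel of $dq_\xi$. Thus $J(\xi)$ is also the order of the determinant of $dq_\xi$ on $M\cap\Pi\cap\{z_0=0\}$.

\section{Expected vanishing and the resultant}\label{sec:wronskian}

\subsection{Passing from a valuation to a lattice}\label{sec:lattice}

Let $X\subset\pr(V)$ be a smooth Fano complete intersection of $c$ quadrics, of dimension $n$. Let $F$ be a prime divisor over $X$, and write $A=A_X(F)$. We take $K=\Bbbk(X)$ and $w=\ord_F$.

Choose a linear form $x_0$ which does not vanish identically on the centre of $F$. Let $p\in V\otimes O$ be the generic point of $X$, normalised by $x_0(p)=1$. Its reduction $x=\bar p$ is the generic point of the centre. We identify $T_p$ with the space of tangent vectors lying in $\ker x_0$, and let $M_0\subset T_p$ be the lattice of integral vectors. As $X$ is smooth, $M_0$ reduces to $T_x$. The forms $q$ on $T_p$ are a regular sequence with smooth zero scheme, and their reductions define $C_x$.

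On a model containing $F$, choose \'etale coordinates $u_1,\dots,u_n$ near a general point of $F$, with $F=\{u_1=0\}$. The derivations
$$D_1=u_1\frac{\partial}{\partial u_1},\qquad D_i=\frac{\partial}{\partial u_i}\quad(i\geq 2)$$
commute and are bounded.

\begin{definition}
The \emph{tangent lattice} of $F$ is the lattice $M\subset M_0$ spanned by the vectors $e_i=D_ip$.
\end{definition}

Choose coordinates $y_i$ on $M_0$ such that $M=\{w(y_i)\geq a_i\}$, with $a_1\geq\dots\geq a_n\geq 0$. The colength of $M$ is one more than the order along $F$ of the Jacobian of the model over $X$. Thus
$$a_1+\dots+a_n=A.$$
The number of vanishing $a_i$ is the rank of the differential of the map from $F$ to $X$, which is the dimension of the centre.

\subsection{The main estimate}

\begin{theorem}\label{thm:estimate}
We have $(n+1)S(F)\leq A+\mu(M)$.
\end{theorem}

\begin{proof}
Write $\mu=\mu(M)$ and $N_k=2^ck^{n+1}/(n+1)!$. Let $R$ be the homogeneous coordinate ring of $X$.

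\emph{Step 1: a basis of $R\otimes K$.} By smoothness there are integral vectors $n_1,\dots,n_c\in\ker x_0$ with $Q_i(p,n_j)=\delta_{ij}$. Let $(x_0,z,v)$ be the coordinates dual to the basis $(p,e_i,n_j)$ of $V\otimes K$. This basis spans a lattice of colength $A$ in $V\otimes O$. The equations of $X$ become
\begin{equation}\label{eqn:equations}
2x_0v_j+q_j(z)+(\text{terms of type }zv\text{ or }vv)=0.
\end{equation}
Put $z'=(z_1,\dots,z_{r-1})$. After replacing the $D_i$ by general $\Bbbk$-linear combinations, the resultant $\Res(q,z')$ computed in the coordinates $z$ has order $2^c\mu$.

Choose monomials $h_a$ forming a basis of $K[z]/(q,z')$. They are a basis of $K[z]$ over $K[q,z']$. By \eqref{eqn:equations}, they are also a basis of $R\otimes K$ over $K[x_0,z',v]$. Setting $x_0=1$, we obtain a basis
$$\mathcal{B}_k=\{v^\beta z'^\gamma h_a:\ |\beta|+|\gamma|+\deg h_a\leq k\}$$
of $R_k\otimes K$. In coordinates defined over $\Bbbk$, the resultant of the equations of $X$ together with $(x_0,z',v)$ has order $2^c(\mu-A)$. By Lemma \ref{lem:cayley}, the determinant of $\mathcal{B}_k$ relative to a $\Bbbk$-basis therefore has order $(\mu-A)N_k+O(k^n)$.

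\emph{Step 2: the Wronskian.} Let $p(t)=\sum_\alpha D^\alpha p\,t^\alpha/\alpha!$, a point of $\hat X$ over $O[[t_1,\dots,t_n]]$. Evaluation at $p(t)$ is a $K$-algebra map $\tau\colon R\otimes K\to K[[t]]$. As the $D_i$ are bounded, all coefficients of $\tau(s)$ have order at least $\ord_F(s)$ when $s\in R_k$. Combining this with \eqref{eqn:S} and Step 1, the family $\tau(\mathcal{B}_k)$ has order at least
\begin{equation}\label{eqn:lower}
\big((n+1)S(F)+\mu-A\big)N_k+o(k^{n+1}).
\end{equation}

We have $\tau(z_i)=t_i+O(t^2)$, and $\tau(v_j)=-q_j(t)/2+O(t^3)$ by \eqref{eqn:equations}. Up to a rational factor, the lowest term of $\tau(v^\beta z'^\gamma h_a)$ is thus $q^\beta t'^\gamma h_a$. These lowest terms are linearly independent. Choosing a minor in each degree produces a block triangular minor of $\tau(\mathcal{B}_k)$. Hence the order of $\tau(\mathcal{B}_k)$ is at most that of its family of lowest terms.

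\emph{Step 3: doubling.} Order the basis $\{q^\beta t'^\gamma h_a\}$ of $K[t]$ lexicographically in $(\beta,\gamma,a)$. Define
$$G(\beta,\gamma,a)=\max_g w(q^\beta t'^\gamma h_a+g),$$
where $w$ is the least order of a coefficient, and $g$ ranges over the span of the later basis elements of the same degree. The order of any subset of the basis is at most the sum of $G$ over that subset. Equality holds for the full basis in a given degree.

We have $G\geq 0$, since $q$ is integral on $M$. Moreover $G$ is non-decreasing in each entry of $\gamma$, since multiplication by $t_i$ for $i\leq r-1$ preserves both $w$ and the ordering.

Consider the map $(\beta,\gamma,a,\epsilon)\mapsto(\beta,2\gamma+\epsilon,a)$, where $\epsilon\in\{0,1\}^{r-1}$. It is injective, and sends the indices of $\mathcal{B}_k$ to indices of polynomials of degree at most $2k+r$. Applying Lemma \ref{lem:cayley} to $(q,t')$ gives
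$$2^{r-1}\sum_{\mathcal{B}_k}G\leq\sum_{\nu\leq 2k+r}\Big(\mu\frac{\nu^n}{n!}+O(\nu^{n-1})\Big)=\mu\frac{(2k)^{n+1}}{(n+1)!}+O(k^n).$$
As $n+1=r+c$, the order of $\tau(\mathcal{B}_k)$ is at most $2\mu N_k+O(k^n)$. Comparison with \eqref{eqn:lower} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Regularity is an open condition, so $x$ is regular and $\mu(M_0)=0$. Then $\mu(M)\leq A$ by \eqref{eqn:compare}, and we apply Theorem \ref{thm:estimate}.
\end{proof}

\section{Chow weights}\label{sec:chow}

The aim of this section is the following inequality, which is the numerical form of Chow stability.

\begin{proposition}\label{prop:chow}
Let $q$ define a smooth complete intersection $Z\subset\pr^{m-1}$ of $c\geq 2$ quadrics over $\Bbbk$, with $m>c$. Let $b_1\geq\dots\geq b_m$ be integers with sum $B$. Then
$$\mu(q,b)\leq\frac{c}{m}B,$$
with equality only if all the $b_i$ are equal.
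\end{proposition}

\subsection{Resultants and Jacobians}

\begin{lemma}\label{lem:jensen}
Suppose $q$ is integral on $M$ and has smooth zero scheme. Then $2\mu(M)$ is at most the average of $J(\xi)$ over the generic roots.
\end{lemma}

\begin{proof}
We work on the chart $z_0=1$ of $\Pi$, where $q$ has $2^c$ distinct zeros with integral coordinates. Take monomials $h_a$ forming a basis modulo $(q,z_0)$. The integral family $\{q^\beta h_a:|\beta|\leq k\}$ contains a basis of the polynomials of degree at most $2k$. By Lemma \ref{lem:cayley}, its order is at least
$$\mu(M)\frac{(2k)^{c+1}}{(c+1)!}+O(k^c).$$

Take Taylor expansions to order $k$ at all the zeros. This is an integral linear map, so the order of the family is at most that of the resulting square determinant. The matrix is block triangular with respect to $|\beta|$. Its $j$-th block is the composition of copies of the invertible matrix $(h_a(\xi))$ with the $j$-th symmetric powers of the Jacobian matrices. Its determinant thus has order
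$$\sum_{j\leq k}\binom{j+c-1}{c}\sum_\xi J(\xi)+O(k^c)=\frac{k^{c+1}}{(c+1)!}\sum_\xi J(\xi)+O(k^c).$$
Now let $k\to\infty$.
\end{proof}

\subsection{Orders of linear forms}

Suppose $m\geq c+2$. Let $v$ be a positive multiple of a divisorial valuation on $Z$, with log discrepancy $A(v)$. Choose a basis of linear forms compatible with $v$. Denote their orders by $v_1\geq\dots\geq v_m=0$, and their divisors by $H_i$.

\begin{lemma}\label{lem:linear}
The following hold.
\begin{enumerate}[(i)]
\item We have $A(v)\geq\sum_{i>c}v_i$. If the centre of $v$ is not a point, then $A(v)\geq v_1+\sum_{i>c+1}v_i$.
\item Suppose $r'=m-2c$ satisfies $1\leq r'\leq c$, and put $l=\lceil r'/2\rceil$. Then
$$v_1+\dots+v_l\leq\frac{2l}{r'}A(v),$$
and the inequality is strict if $r'$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ At a general point of the centre, some $m-1-c$ of the $m-1$ affine coordinates have independent differentials. The corresponding $H_i$ form a simple normal crossing divisor there, which gives the first bound. By Lemma \ref{lem:gauss}, $H_1$ has finitely many singular points. So if the centre is not a point, we may include the first coordinate among those chosen.

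$(ii)$ Note that $l<c\leq\dim Z$. Put $D=H_1+\dots+H_l$. By Lemma \ref{lem:gauss}, $D$ has simple normal crossings outside a set of dimension at most $l-1$. For small $\epsilon>0$, the multiplier ideal $\J=\J(Z,(1-\epsilon)D)$ therefore defines a subscheme $W$ of dimension at most $l-1$. Nadel vanishing \cite[Theorem 9.4.8]{lazarsfeld} gives $H^i(\J(j))=0$ for $i>0$ and $j\geq l-r'$.

Let $t=2l-r'\in\{0,1\}$. We claim that the ideal sheaf $I_W$ of $W$ in $\pr^{m-1}$ is $t$-regular. For $1\leq i\leq l$, the group $H^i(I_W(t-i))$ vanishes by the above, since $H^i(I_Z(j))=0$ for all $j$. For $i>l$ it vanishes because $\dim W<l$. Thus $I_W(t)$ is globally generated \cite[Theorem 1.8.3]{lazarsfeld}.

If $r'$ is even, $W$ is empty, and so $v(D)\leq A(v)$. If $r'$ is odd, $W$ is empty or linear, so $I_W$ contains $m-l$ independent linear forms. Hence $v(\J)\leq v_{m-l}$. Using $(i)$ and $m-l-c>r'$, we obtain
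$$v(D)\leq A(v)+v_{m-l}\leq A(v)\Big(1+\frac{1}{m-l-c}\Big)<\frac{2l}{r'}A(v).\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{prop:chow}}

Adding a constant to the $b_i$ changes both sides equally, so we may assume $b_m\geq 0$. Write $\mu=\mu(q,b)$, and let $M$ be the corresponding lattice over $\Bbbk(\pi)$.

A generic root $\xi$ is a generic point of a component of $\hat Z$. It therefore induces a valuation $v_\xi$ on a component of $Z$. This valuation is either trivial or a multiple of a divisorial valuation \cite[Lemma 4.1]{BHJ}; in the first case we set $A(v_\xi)=0$. Put
$$\rho(\xi)=\min_i w(y_i(\xi)),\qquad\alpha(\xi)=A(v_\xi)+(m-2c)\rho(\xi).$$

Let $\omega$ be the form on $\hat Z\setminus\{0\}$ with $dq_1\wedge\dots\wedge dq_c\wedge\omega=dy_1\wedge\dots\wedge dy_m$. Its value on the derivatives of $\xi$ in Section \ref{sec:roots}(b) has order $B-J(\xi)$. On the other hand, choose a coordinate $y$ with $w(y(\xi))=\rho(\xi)$. By homogeneity and the definition of log discrepancy, there are rational functions $\phi$ and $g_i$ on $Z$ such that
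$$\omega=y^{m-2c}\phi\,\frac{dy}{y}\wedge\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_{m-c-1}}{g_{m-c-1}},\qquad v_\xi(\phi)=A(v_\xi).$$
Logarithmic forms take integral values on bounded derivations, so $B-J(\xi)\geq\alpha(\xi)$. Lemma \ref{lem:jensen} now gives
\begin{equation}\label{eqn:key}
2\mu\leq B-2^{-c}\sum_\xi\alpha(\xi).
\end{equation}

We make two further observations. If $m\geq c+2$, then since $\xi\in M$, the orders $v_i$ associated to $v_\xi$ satisfy
\begin{equation}\label{eqn:dominate}
\rho(\xi)+v_i\geq b_i.
\end{equation}
Also, if $l'=l$ and $m-2l>c$ in \eqref{eqn:window}, then $q|_{T'}$ again defines a smooth complete intersection. Indeed, by Lemma \ref{lem:gauss}, the subspace $y_1=\dots=y_l=0$ is transverse to $Z$ outside a set of dimension at most $l-1$, and $l$ general hyperplanes avoid this set.

We now argue by induction on $m$.

\emph{Case 1: $m\leq 2c$.} Put $s=(B-\mu)/(m-c)$. We claim that
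\begin{equation}\label{eqn:rho}
2^{-c}\sum_\xi\rho(\xi)\leq s.
\end{equation}
Consider the polynomial $\Res(q,\ell_1,\dots,\ell_{m-c})$, and give weight $b_j$ to the coefficient of $y_j$ in each $\ell_i$. By \eqref{eqn:dual}, the largest weight of a monomial is $2^c(m-c)s$. By symmetry in the $\ell_i$, there is such a monomial to which $\ell_1$ contributes at most $2^cs$.

Take all the $\ell_i$ generic in $M^*$, and then replace $\ell_1$ by a form $\ell$ with generic coefficients of order zero. By the above, this raises the order of the resultant by at most $2^cs$. It multiplies the resultant by $\prod_\xi\ell(\xi)/\ell_1(\xi)$, which has order $\sum_\xi\rho(\xi)$. This proves \eqref{eqn:rho}.

From \eqref{eqn:key} and \eqref{eqn:rho} we obtain $2\mu\leq B+(2c-m)s$. This is equivalent to $B\leq ms$, and hence to $\mu\leq cB/m$.

If equality holds, then every $v_\xi$ is trivial, and the average of $\rho$ is at most $B/m$. When $m\geq c+2$, \eqref{eqn:dominate} gives $\rho(\xi)\geq b_1$, so the $b_i$ are equal. When $m=c+1$, B\'ezout's theorem shows that at most $2^{c-l}$ of the $2^c$ points of $Z$ satisfy $y_1=\dots=y_l=0$. The average of $\rho$ is then at least
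$$b_m+\sum_{l=1}^c(b_l-b_{l+1})(1-2^{-l}).$$
Since $c\geq 2$, we have $1-2^{-l}>l/m$ for $1\leq l\leq c$. So this exceeds $B/m$ unless the $b_i$ are equal.

\emph{Case 2: $2c<m\leq 3c$.} In the notation of Lemma \ref{lem:linear},
$$\sum_iv_i\leq\frac{c}{l}\sum_{i\leq l}v_i+\sum_{i>c}v_i\leq\frac{m}{r'}A(v_\xi).$$
Together with \eqref{eqn:dominate}, this gives $\alpha(\xi)\geq r'B/m$. Thus $\mu\leq cB/m$ by \eqref{eqn:key}.

Suppose equality holds and the $b_i$ are not all equal. Normalise $b_m=0$ and fix a root. Equality at each step forces
$$b_i=v_i,\qquad r'=2l,\qquad b_1=\dots=b_c>0,\qquad\sum_{i>c}b_i=lb_1.$$
Thus $B=(c+l)b_1$ and $\mu=cb_1/2$. By \eqref{eqn:window} and Case 1,
$$\mu\leq\frac12\sum_{i=l+1}^{m-l}b_i\leq\frac{cb_1}{2}.$$
Both inequalities are equalities, so the $2c$ weights $b_{l+1},\dots,b_{m-l}$ are equal and have sum $cb_1$. This contradicts $b_{l+1}=b_1>0$.

\emph{Case 3: $m>3c$.} Put $B'=b_{c+1}+\dots+b_{m-c}$. If the centre of $v_\xi$ is a point, then $v_{m-1}>0$. As $c\geq 2$, Lemma \ref{lem:linear}$(i)$ and \eqref{eqn:dominate} then give $\alpha(\xi)>B'$. In all other cases, including that of the trivial valuation, we get $\alpha(\xi)\geq B'+b_1-b_{c+1}$. Hence
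$$2\mu\leq B-B',$$
with equality only if $b_1=b_{c+1}$.

By \eqref{eqn:window} and induction, we also have $(m-2c)\mu\leq cB'$, with equality only if $b_{c+1}=\dots=b_{m-c}$. Adding $c$ times the first inequality gives $m\mu\leq cB$. Equality forces $\mu=cb_1$, so that $B=mb_1$ and the $b_i$ are equal. \qed

\section{Proofs of the main results}\label{sec:proofs}

We return to the notation of Section \ref{sec:lattice}, with $c\geq 2$ and $n\geq 3$. If $F$ is a divisor on $X$, then $F\sim dL$ for some $d\geq 1$, by the Lefschetz theorem. In this case $rS(F)=r/(d(n+1))<1=A$. We may therefore assume that the centre of $F$ has codimension at least two, that is,
$$a_2>0.$$
By Theorems \ref{thm:FL} and \ref{thm:estimate}, it remains to prove
\begin{equation}\label{eqn:goal}
\mu(M)<\frac{c}{r}A.
\end{equation}

\subsection{The case $r>c$}

By Lemma \ref{lem:lines}, the reduction $\bar q$ is a regular sequence. Moreover $C_x$ meets a general subspace $T'$ of codimension $c-1$ in a smooth complete intersection. Since $\dim T'=r$, combining \eqref{eqn:window} with Proposition \ref{prop:chow} gives
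$$\mu(M)\leq\mu(\bar q,a)\leq\frac{c}{r}(a_1+\dots+a_r)\leq\frac{c}{r}A.$$

Suppose equality holds throughout. Then $a_1=\dots=a_r>0$, the remaining $c-1$ weights vanish, and $\mu(\bar q,a)=ca_1$. So the Chow form of $C_x$ involves only $y_1,\dots,y_r$. Choose $u\neq 0$ in their common kernel. Then $C_x$ is invariant as a set under the maps $\xi\mapsto\xi+ty_i(\xi)u$, for $i\leq r$.

Now $C_x$ is a complete intersection of dimension $r-2$ whose singular locus has dimension at most $c-2$, so it is reduced. Its ideal is therefore invariant too. It follows that $y_1\bar q_\lambda(u,\cdot)$ and $y_2\bar q_\lambda(u,\cdot)$ lie in the span of $\bar q$. Two independent members of this span cannot have a common factor, so $\bar q_\lambda(u,\cdot)=0$ for all $\lambda$. Then $u\in C_x$ and $d(u)=c$, contrary to Lemma \ref{lem:lines}$(i)$. This proves \eqref{eqn:goal}.

\subsection{Moving the base point}

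So far we have only used the reduction of $q$. The remaining cases also use its dependence on $p$. Let $\Omega$ be as in Section \ref{sec:roots}, and extend the $D_i$ to bounded derivations of $\Omega$ by setting $D_i\theta=0$.

For a primitive vector $\xi\in M_0$ over $\Omega$, let $\sigma(\xi)$ be the largest order on $M_0$ of the linear form $q_\lambda(\xi,\cdot)$, as $\lambda$ ranges over primitive integral vectors.

\begin{lemma}\label{lem:moving}
Suppose all $q_j(\xi)$ have order at least $\epsilon\in(0,\infty]$. Then
$$\min\{\sigma(\xi),\epsilon\}\leq d(\bar\xi)\,a_1.$$
\end{lemma}

\begin{proof}
Define an integral endomorphism $E$ of $\Lambda\otimes\Omega$ by requiring the linear form
$$\phi_\lambda=Q_\lambda\xi-Q_{E\lambda}p$$
to vanish on $n_1,\dots,n_c$. This form vanishes on $p$ and restricts to $q_\lambda(\xi,\cdot)$ on $M_0$.

Suppose $\lambda$ is integral and $\phi_\lambda$ has order at least $t$, where $t\leq\epsilon$. Differentiating $Q_{E\lambda}(p,\xi)=0$, with the coefficients $E\lambda$ held fixed, gives
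$$q_{E\lambda}(\xi,e_i)=-Q_{E\lambda}(p,D_i\xi)=\phi_\lambda(D_i\xi)-Q_\lambda(\xi,D_i\xi).$$
The last term equals $\frac12\sum_j\lambda_jD_i(q_j(\xi))$, and so has order at least $\epsilon$. Thus $q_{E\lambda}(\xi,\cdot)$ has order at least $t$ on $M$. As $\pi^{a_1}M_0\subset M$, the form $\phi_{E\lambda}$ has order at least $t-a_1$.

Put $d=d(\bar\xi)$, and suppose that the inequality fails. Iterating the above, we find a primitive $\lambda$ such that the reductions of $\lambda,E\lambda,\dots,E^d\lambda$ all lie in the $d$-dimensional kernel of $\lambda\mapsto\bar\phi_\lambda$. They span a non-zero subspace invariant under $\bar E$. An eigenvector $\lambda'$ in this subspace, with eigenvalue $\kappa$, satisfies $Q_{\lambda'}(\bar\xi-\kappa x)=0$. But $\bar\xi-\kappa x$ is a non-zero point of $\hat X$, so this contradicts smoothness.
\end{proof}

\subsection{The case $r=c$}

Here $x$ is still regular, so $\mu(M_0)=0$ and $\mu(M)\leq A$. Suppose $\mu(M)=A$. We use the generic roots and the subspace $\Pi$ associated to $M_0$.

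The subspace $\Pi$ is cut out by forms in $M_0^*\subset M^*$. By \eqref{eqn:dual}, the product $\prod_\xi\ell(\xi)$ is therefore integral for every $\ell\in M^*$. For general $\ell$, each factor has order $\min_i(w(y_i(\xi))-a_i)$, which is at most zero. Hence every generic root lies in $M$.

The reduction of a generic root is a generic point of a component of $C_x$, which has dimension $c-2$. Thus $d(\bar\xi)\leq 1$ by Lemma \ref{lem:lines}$(i)$. Lemma \ref{lem:moving} then gives
$$J(\xi)=\sigma(\xi)\leq a_1.$$
Let $g$ be $y_1^2$ or $y_1y_2$. Since $a_2>0$, we conclude that $w(g(\xi))>J(\xi)$ for every generic root.

Let $\mathcal{A}$ be the quotient by $(q)$ of the ring of integral polynomials on the chart $z_0=1$ of $\Pi$. This is a finite free complete intersection over the valuation ring. By a theorem of Tate \cite[Appendix]{MR}, its dual for the trace form is $j^{-1}\mathcal{A}$, where $j$ is the Jacobian of $q$. For some $\varpi$ of positive order, $g/(\varpi j)$ is integral at every root, and so lies in this dual. Thus $g\in\varpi\mathcal{A}$.

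It follows that, after reduction, $y_1^2$ and $y_1y_2$ vanish on the scheme defined by $\bar q$ in $\pr(\bar\Pi)$. The ideal $(\bar q)$ is saturated, so both forms lie in the span of the regular sequence $\bar q|_{\bar\Pi}$. They are independent and have a common factor, which is impossible. This proves \eqref{eqn:goal}.

Since $n\geq 2c-1$ is equivalent to $r\geq c$, the proof of Theorem \ref{thm:main} is complete. \qed

\subsection{Three quadrics}

For $c=3$, Theorem \ref{thm:main} covers $n\geq 5$. Theorem \ref{thm:three} therefore follows from the next statement.

\begin{proposition}
Suppose $n\geq 3$, $r\leq 2$ and $r<c\leq r+2$. Then $X$ is K-stable.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:lines}$(iii)$, $C_x$ has codimension at least $c-1$. After a general change of basis of $\Lambda$, the forms $\bar q_1,\dots,\bar q_{c-1}$ are thus a regular sequence. Apply Section \ref{sec:roots} to $M_0$ and to $q_1,\dots,q_{c-1}$. Then $\Pi$ is a generic subspace of dimension $c$, and the product formula for resultants gives
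$$2^c\mu(M_0)=\sum_\xi w(q_c(\xi)),$$
where the sum is over the $2^{c-1}$ generic roots, counted with multiplicity.

Suppose $\epsilon=w(q_c(\xi))>0$. By property (b), the differential $dq_\xi$ has order at least $\epsilon$ on all but $c-1$ vectors of a basis of $M_0$. Some primitive combination of its $c$ components annihilates those $c-1$ vectors, so $\sigma(\xi)\geq\epsilon$. By property (a), $\bar\xi$ is a generic point of a subvariety of $C_x$ of dimension at least $r-1$. Hence $d(\bar\xi)\leq c-r$, by Lemma \ref{lem:lines}$(i)$.

Lemma \ref{lem:moving} now gives $\epsilon\leq(c-r)a_1$, and so $\mu(M_0)\leq(c-r)a_1/2$. Since $a_1<A$ and $r\leq 2$, inequality \eqref{eqn:compare} yields
$$\mu(M)<\frac{c-r}{2}A+A\leq\frac{c}{r}A.\qedhere$$
\end{proof}

\begin{remark}
For arbitrary $r<c$, the same reasoning reduces K-stability to the bound $\mu(M_0)<(c-r)A/r$ on the order of vanishing of the resultant of the second fundamental form. We do not know whether this bound always holds.
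\end{remark}

\end{document}
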